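\documentclass{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\C}{{\bf C}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\PP}{{\bf P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\St}{{\rm St}}
\newcommand{\sgn}{{\rm sgn}}

\begin{document}

\title[Hurwitz spaces of degree $6$]
{Six points on a genus one curve, elliptic surfaces, and the unirationality of Hurwitz spaces of degree $6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Hurwitz space of simply branched covers of the projective line of degree $6$ and genus $g$.
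Its unirationality was known for finitely many values of $g$. We prove that it is unirational over $\Q$ for every $g$.
In particular, the locus of hexagonal curves is unirational in every genus.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In this paper, we prove that the general hexagonal curve of any genus can be written down with free parameters.
We begin with the definition of the spaces involved.

A cover $\pi\colon C\to\PP^1$ of degree $d\geq3$, where $C$ is a smooth connected projective curve of genus $g$,
is \emph{simply branched} if it has $2g+2d-2$ distinct branch points.
The Hurwitz space $\cH_{g,d}$ is the fine moduli space of such covers, the target being fixed.
It is a geometrically irreducible variety over $\Q$, and the branch divisor defines a quasi-finite dominant map
$\cH_{g,d}\to{\rm Sym}^{2g+2d-2}\PP^1$ (cf.\ \cite{Fulton}).
The closure of the image of $\cH_{g,d}$ in the moduli space of curves ${\mathcal M}_g$ is the
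$d$-gonal locus ${\mathcal M}^1_{g,d}$.

When $d\leq5$, the space $\cH_{g,d}$ is unirational for every $g$.
This goes back to Petri \cite{Petri}; see also \cite{AC}, \cite{Schreyer}.
It is explained by the structure theorems for covers of degree $\leq5$ \cite{CE}, \cite{Casnati},
which describe a cover by freely chosen sections of vector bundles.
No description of this kind is known in degree $6$.
Arbarello--Cornalba \cite{AC} proved the unirationality of $\cH_{g,6}$ for $g\leq10$ and $g=12$.
Using liaison in $\PP^1\times\PP^2$ and computer algebra, Gei\ss\ \cite{Geiss} proved it for
$$
g\leq28
\qquad\hbox{and}\qquad
g=30,\,31,\,33,\,35,\,36,\,40,\,45.
$$
To our knowledge, the question has remained open for all larger genera.
We refer to Schreyer--Tanturri \cite{ST} for a survey of the known cases and the open problems,
and to \cite{FM} for the Kodaira dimension of Hurwitz spaces.
Our main result settles the case of degree $6$.

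\begin{theorem}\label{Theorem0.1}
For every $g\geq0$, the Hurwitz space $\cH_{g,6}$ is unirational over $\Q$.
In particular, ${\mathcal M}^1_{g,6}$ is unirational over $\Q$ for every $g\geq2$.
\end{theorem}

We argue by induction on $g$, for which one more datum is needed.
Let $\cP_g$ be the moduli space of covers in $\cH_{g,6}$ that are unramified over $0\in\PP^1$,
together with an unordered pair of distinct points of $\pi^{-1}(0)$.
It is finite \'etale of degree $15$ over an open subset of $\cH_{g,6}$.
It is geometrically irreducible: translations of $\PP^1$ move $0$ along arbitrary loops in the complement
of the branch points, and the monodromy group $S_6$ is transitive on pairs.

\begin{theorem}\label{Theorem0.2}
For every $g\geq1$, there exist an integer $\nu$ and a dominant rational map
$\cP_g\times\PP^{\nu}\dashrightarrow\cP_{g+3}$ defined over $\Q$.
\end{theorem}

Let us outline the construction.
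We embed the cover $C$ as a multisection in a genus one fibration $f\colon S\to\PP^1$
whose fiber over $0$ is a cycle of rational curves.
The four unmarked points of $\pi^{-1}(0)$ lie on one component $\Theta$, and the two marked points do not.
A smooth member of $|C+\Theta|$ is then a cover of degree $6$ and genus $g+3$,
and it meets $\Theta$ in a new pair of points.

Two conditions on $m=\chi(\cO_S)$ compete here.
For $C+\Theta$ to move as needed, $m$ should be at most about $g/5$.
For a general $C$ to lie on such a surface, $m$ should be at least about $g/5$.
The agreement of these two bounds is special to degree $6$.
To construct $S$ with rational parameters, we use the fact that the moduli space of six-pointed genus one curves
is birational to the Grassmannian $G(2,5)$, on which $S_6$ acts through its outer automorphism.
The surface $S$ is thus given by two sections of twists of a vector bundle of rank $5$ on $\PP^1$.

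Lekili--Polishchuk \cite{LP} identified $G(2,5)$ with one of the compactifications of ${\mathcal M}_{1,6}$
constructed by Smyth \cite{Smyth}. Since we need the $S_6$-action and two degenerations explicitly,
we derive what we use from the addition theorem for elliptic functions.
The vector bundles associated with a cover and a representation of the symmetric group were studied by
Castryck--Vermeulen--Zhao \cite{CVZ}.
The passage from $C$ to $C+\Theta$ is analogous to an elementary biliaison \cite{Hartshorne}.

The plan of the paper is the following.
Sect.\,\ref{sect:1} introduces two representations of $S_6$, and
Sect.\,\ref{sect:2} relates them to six points on a genus one curve.
In Sect.\,\ref{sect:3}, we determine the splitting types of three vector bundles attached to a general cover.
In Sect.\,\ref{sect:4}, we construct the surface $S$.
Theorems~\ref{Theorem0.1} and \ref{Theorem0.2} are proved in Sect.\,\ref{sect:5}.
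The character computation used in Sect.\,\ref{sect:1} is given in the Appendix.

\section{Representations of $S_6$}\label{sect:1}

We work over $\C$, except where a field of definition is specified.
Let $\St$ be the standard representation of $S_6$, of dimension $5$, and let $\sgn$ be the sign character.

\subsection{Cocycles}
Let $I$ be a finite set. For an antisymmetric matrix $c=(c_{ij})_{i,j\in I}$, set
$$
(\partial c)_{ijk}:=c_{ij}+c_{jk}+c_{ki}.
$$
Let $Z_I$ be the vector space of all $\partial c$.
The kernel of $\partial$ consists of the matrices $(h_i-h_j)$, so that $\dim Z_I=\binom{|I|-1}{2}$.
We write $Z$ for $Z_{\{1,\ldots,6\}}$. Then $Z\cong\Lambda^2\St$.
Let $e\in Z$ be the image under $\partial$ of the matrix whose only non-zero entries are $c_{12}=-c_{21}=1$.

\subsection{The Pl\"ucker cone}\label{subsect:1.2}
Let $W$ be the twist of $\St$ by an outer automorphism of $S_6$.
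Thus $W$ is the space of functions with sum zero on a set $\Omega$ of six elements,
and the $15$ transpositions of $S_6$ act on $\Omega$ as the $15$ involutions without fixed points.
For a transposition $\tau$, the invariant subspace $W^\tau$ has dimension $2$.
Let $N$ and $N'$ be the $(+1)$- and $(-1)$-eigenspaces of $(12)$ in $W$.

By Sect.\,\ref{sect:6}, there is an isomorphism $Z\cong\Lambda^2W\otimes\sgn$.
We fix one defined over $\Q$. Let
$$
Y\subset Z
$$
be the cone of decomposable vectors, which is irreducible of dimension $7$. We have
$$
Z=Z_{-1}\oplus Z_0\oplus Z_1,
\qquad
Z_{-1}:=\Lambda^2N,\quad Z_0:=N\otimes N',\quad Z_1:=\Lambda^2N'.
$$
For $s\in\C^*$, let $\lambda(s)$ act on $Z_k$ by $s^k$. Then $\lambda(s)$ preserves $Y$.

\begin{lemma}\label{Lemma1.1}
\begin{itemize}
\item[(1)]
Let $a\in Z$. If there are numbers $x_{ij}=x_{ji}$ with $a_{ijk}^2=x_{ij}+x_{jk}+x_{ki}$ for all distinct $i,j,k$,
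then $a\in Y$.
\item[(2)]
We have $Z_{-1}=\C e$. The space $Z_0$ consists of the $\partial c$ with $c$ supported on $\{3,4,5,6\}$,
and the restriction map $Z_0\to Z_{\{2,\ldots,6\}}$ is an isomorphism.
\end{itemize}
\end{lemma}

\begin{proof}
{\bf (1)}
Consider the quadratic form
$$
Q(a):=\sum_{i\in\{1,2\}}\sum_{j\in\{3,4\}}\sum_{k\in\{5,6\}}(-1)^{i+j+k}a_{ijk}^2.
$$
If the only non-zero entries of $c$ above the diagonal are $c_{13}=c_{35}=1$, then $Q(\partial c)=-2$.
Hence $Q\neq0$. Up to sign, $Q$ is the image of a polytabloid of shape $(3,3)$ under the equivariant map
$\{i,j,k\}\mapsto a_{ijk}^2$. Its translates therefore span a copy of the Specht module $S^{(3,3)}$
in ${\rm Sym}^2Z^\vee$. The Pl\"ucker quadrics span a copy of $\Lambda^4W^\vee$.
By Sect.\,\ref{sect:6}, we have $\Lambda^4W^\vee\cong S^{(3,3)}$, and this representation occurs exactly once
in ${\rm Sym}^2Z^\vee$. Thus the translates of $Q$ define $Y$.
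Under the hypothesis they all vanish at $a$, because every $x_{ij}$ cancels.

{\bf (2)}
The restriction of $Z$ to the centralizer $S_2\times S_4$ of $(12)$ is $\Lambda^2(\sgn_{S_2}\oplus\C^4)$,
where $\C^4$ is the permutation representation of $S_4$. It contains exactly one stable line.
Since $Z_{-1}$ and $\C e$ are both stable, they coincide.
Because of the twist by $\sgn$, the six-dimensional space $Z_0$ is the space of invariants of $(12)$.
If $c$ is supported on $\{3,4,5,6\}$, then $\partial c$ is invariant and $(\partial c)_{2jk}=c_{jk}$ for $j,k\geq3$.
The remaining assertions follow by comparing dimensions.
\end{proof}

\section{Six points on a genus one curve}\label{sect:2}

\subsection{The invariants $a_{ijk}$}
Assume $|I|\geq5$. Let $M_I$ be the moduli space of triples $(X,\omega,(p_i)_{i\in I})$,
where $X$ is a smooth curve of genus one, $\omega$ is a non-zero regular differential,
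and the $p_i$ are distinct points of $X$.
Such a triple has no non-trivial automorphisms, and $M_I$ is irreducible of dimension $|I|+1$.
The Jacobian of $X$ has a unique equation
\begin{equation}\label{eqn:W}
y^2=x^3+Ax+B,\qquad \omega=dx/2y.
\end{equation}
We set $\Delta:=4A^3+27B^2$ and write $p_i-p_j=(x_{ij},y_{ij})$.

For distinct $i,j,k$, the non-zero points $p_i-p_j$, $p_j-p_k$, $p_k-p_i$ have sum zero.
They are therefore cut out by a line $y+a_{ijk}x=b_{ijk}$, and
\begin{equation}\label{eqn:line}
x^3+Ax+B-(b_{ijk}-a_{ijk}x)^2=(x-x_{ij})(x-x_{jk})(x-x_{ki}).
\end{equation}
Uniformize $X$ so that $\omega=dz$, and lift $p_i$ to $z_i\in\C$. Then $x=\wp(z)$ and $y=\wp'(z)/2$.
The addition theorem for the Weierstrass $\zeta$-function gives
\begin{equation}\label{eqn:zeta}
a_{ijk}=\zeta(z_i-z_j)+\zeta(z_j-z_k)+\zeta(z_k-z_i).
\end{equation}
We thus obtain a morphism $a\colon M_I\to Z_I$, defined over $\Q$ and equivariant for permutations of $I$.
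Multiplying $\omega$ by $\mu$ multiplies $a$ by $\mu^{-1}$.

\begin{proposition}\label{Proposition2.1}
\begin{itemize}
\item[(1)]
The functions $x_{ij}$, $y_{ij}$, $A$, $B$ are homogeneous polynomials in $a$ with rational coefficients,
of degrees $2$, $3$, $4$, $6$. In particular, $a$ is injective, and it is dominant when $|I|=5$.
\item[(2)]
For $I=\{1,\ldots,6\}$, the map $a$ is an isomorphism from $M_I$ onto the open subset $\{\Delta\neq0\}$ of $Y$.
\end{itemize}
\end{proposition}

\begin{proof}
{\bf (1)}
By \eqref{eqn:line}, we have $a_{ijk}^2=x_{ij}+x_{jk}+x_{ki}$.
If $J\subset I\setminus\{i,j\}$ has three elements, it follows that
$$
6x_{ij}=2a_J^2+2\sum_{k\in J}a_{ijk}^2-\sum_{\{k,l\}\subset J}(a_{ikl}^2+a_{jkl}^2).
$$
The equation of the line gives $y_{ij}+y_{kj}=a_{ijk}(x_{jk}-x_{ij})$.
Applied to the three pairs among three indices different from $j$, this determines $y_{ij}$.
Finally, $b_{ijk}=y_{ij}+a_{ijk}x_{ij}$, and \eqref{eqn:line} determines $A$ and $B$.
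When $|I|=5$, both $M_I$ and $Z_I$ have dimension $6$.

{\bf (2)}
By Lemma~\ref{Lemma1.1} (1), the image of $a$ lies in $Y$. It is dense, since $\dim M_I=7$.
Over $\{\Delta\neq0\}\subset Y$, consider the curve \eqref{eqn:W}, with origin $p_6$ and
with $p_i:=(x_{i6},y_{i6})$ for $i\leq5$.
By density, these points lie on the curve, $p_i-p_j=(x_{ij},y_{ij})$, and the identities for the lines hold.
In particular, the $p_i$ are distinct, and we obtain the inverse of $a$.
\end{proof}

From now on, $x_{ij}$, $y_{ij}$, $A$, $B$, $\Delta$ are regarded as regular functions on $Y$.

\subsection{The collision of two points}

\begin{lemma}\label{Lemma2.2}
Let $\Phi$ be one of the functions $A$, $B$, $x_{ij}$ with $\{i,j\}\neq\{1,2\}$.
Then $\Phi(\lambda(s)v)$ and $s^2x_{12}(\lambda(s)v)$ extend to regular functions of $(s,v)\in\C\times Y$.
\end{lemma}

\begin{proof}
Take a point of $M_{\{2,\ldots,6\}}$ and $\gamma\in\C^*$, and add the point $z_1=z_2+\gamma s$.
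By \eqref{eqn:zeta}, the invariant of the six points is $a(s)=e/(\gamma s)+O(1)$.
Set $v(s):=\lambda(s)^{-1}a(s)\in Y$.
As $s\to0$, the component of $v(s)$ in $Z_{-1}$ tends to $e/\gamma$.
Its component in $Z_0$ is the average of $a(s)$ and its transform by $(12)$.
This tends to the invariant of the five points $p_2,\ldots,p_6$, under the isomorphism of Lemma~\ref{Lemma1.1} (2).

By the standard chart of the Grassmannian, the open subset of $Y$ where the $Z_{-1}$-component is non-zero
projects isomorphically onto $(Z_{-1}\setminus\{0\})\times Z_0$.
Hence $v(s)$ has a limit $v(0)\in Y$. By Proposition~\ref{Proposition2.1} (1),
the limits obtained in this way are Zariski dense in $Y$.

Write $\Phi(\lambda(s)v)=\sum_{k\geq k_0}s^k\Phi_k(v)$ with $\Phi_k\in\C[Y]$ and $\Phi_{k_0}\neq0$.
Choose the above data so that $\Phi_{k_0}(v(0))\neq0$.
Then $\Phi(a(s))=s^{k_0}(\Phi_{k_0}(v(0))+o(1))$.
Since $\Phi(a(s))$ is bounded, we get $k_0\geq0$.
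The same argument applies to $x_{12}$, because $x_{12}(a(s))=\wp(\gamma s)=O(s^{-2})$.
\end{proof}

\subsection{The degeneration to a cycle}
Let $R:=Y\cap Z_0$ be the cone of tensors of rank $\leq1$ in $N\otimes N'$. It is irreducible of dimension $4$.
For $\kappa\in\C^*$ and distinct $u_3,\ldots,u_6\in\C^*$, define $r(\kappa,u)\in Z_0$ by
$$
r(\kappa,u):=\partial c,
\qquad
c_{ij}:=\kappa\,\frac{u_i+u_j}{u_i-u_j}\quad(i,j\geq3,\ i\neq j),
$$
all other entries of $c$ being zero.

\begin{lemma}\label{Lemma2.3}
\begin{itemize}
\item[(1)]
For every $\gamma\in\C$, the point $\gamma e+r(\kappa,u)$ lies in $Y$.
At this point, \eqref{eqn:W} is the nodal cubic $y^2=(x-\kappa^2/3)^2(x+2\kappa^2/3)$.
For $i\leq2<j$, the point $(x_{ij},y_{ij})$ is the node.
For $i,j\geq3$, it is the point $u_i/u_j$ of the smooth locus, suitably identified with the group $\C^*$.
\item[(2)]
The points $r(\kappa,u)$ are dense in $R$. The function $\kappa^2=3x_{13}|_R$ is not a square in $\C(R)$.
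\end{itemize}
\end{lemma}

\begin{proof}
{\bf (1)}
Consider $X=\C^*/q^{\bf Z}$ with $\omega=du/(2\kappa u)$ and with the six points
$\sqrt q\,w_1,\sqrt q\,w_2,u_3,\ldots,u_6$. Then
$$
\wp=\frac{\kappa^2}{3}+4\kappa^2\sum_{l\in{\bf Z}}\frac{q^lu}{(1-q^lu)^2}+O(q).
$$
Up to a linear function of $z$, which does not affect \eqref{eqn:zeta}, we have
$$
\zeta=\kappa\,\frac{u+1}{u-1}
+2\kappa\sum_{l\geq1}\left(\frac{q^lu^{-1}}{1-q^lu^{-1}}-\frac{q^lu}{1-q^lu}\right).
$$
Let $q\to0$. For $i\leq2<j$, the value of this expression at $z_i-z_j$ tends to $-\kappa$.
The antisymmetric matrix with only these entries is killed by $\partial$.
Hence $a$ tends to $\gamma e+r(\kappa,u)$ with $\gamma=\kappa(w_1+w_2)/(w_1-w_2)$.
The expansions of $\wp$ and $\wp'$ give (1) for these values of $\gamma$, and then for all $\gamma$ by continuity.

{\bf (2)}
By (1), the point $r(\kappa,u)$ determines $\kappa^2$ and
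$x_{i6}=\kappa^2/3+4\kappa^2u_iu_6/(u_i-u_6)^2$ for $i=3,4,5$.
It therefore determines $\kappa$ and the ratios $u_i/u_6$ up to finitely many choices, which proves the density.
If $\kappa^2$ were a square in $\C(R)$, then $\kappa$ would be a rational function of $r(\kappa,u)$.
This is impossible, because $r(-\kappa,u^{-1})=r(\kappa,u)$.
\end{proof}

\section{Vector bundles attached to a cover}\label{sect:3}

Let $\pi\colon C\to\PP^1$ be a cover in $\cP_g$, and let $t$ be the coordinate of $\PP^1$. We set
$$
n:=g+5,
$$
so that $\pi$ has $2n$ branch points.
Let $\widetilde\pi\colon\widetilde C\to\PP^1$ be the Galois closure, with group $S_6$.
Over an unbranched point, the points of $\widetilde C$ are the numberings of the fiber of $\pi$.
For a representation $M$ of $S_6$, set
$$
\cV_M:=(M\otimes\widetilde\pi_*\cO_{\widetilde C})^{S_6}.
$$
At a point of $\widetilde C$ fixed by a transposition $\tau$, choose a local coordinate $s$ with $\tau^*s=-s$.
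The local sections of $\cV_M$ are then the functions
\begin{equation}\label{eqn:local}
v^+(s^2)+s\,v^-(s^2),
\end{equation}
where $v^\pm$ takes values in the $(\pm1)$-eigenspace of $\tau$.
Hence $\deg\cV_M=-n\cdot{\rm codim}\,M^\tau$. We define
$$
\cE:=\cV_{\St}^\vee=(\pi_*\cO_C/\cO_{\PP^1})^\vee,
\qquad
\cV:=\cV_W.
$$

Number the points $p_1,\ldots,p_6$ of $\pi^{-1}(0)$ so that the marked pair is $\{p_1,p_2\}$.
This identifies the fiber of $\cV$ at $0$ with $W$.
The subspace $N$ of this fiber depends only on the marked pair, since $N$ is stable under $S_2\times S_4$.
Let $\cV'\subset\cV$ be the subsheaf of sections whose value at $0$ lies in $N$.
The bundles $\cE$, $\cV$, $\cV'$ have rank $5$ and degrees $n$, $-3n$, $-3n-3$.

A vector bundle $\bigoplus\cO(d_i)$ on $\PP^1$ is \emph{balanced} if $|d_i-d_j|\leq1$ for all $i,j$.
This is an open condition in families.

\begin{proposition}\label{Proposition3.1}
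If $g\geq1$, then $\cE$, $\cV$ and $\cV'$ are balanced for a general point of $\cP_g$.
\end{proposition}

The assertion about $\cE$ is due to Ballico \cite{Ballico}.
We treat the three bundles together by degenerating to nodal covers, a method also used in \cite{DP}.

\begin{proof}
{\bf Step 1.}
A \emph{configuration} $\Gamma$ of size $k$ consists of distinct points $t_1,\ldots,t_k\in\C$
and transpositions $\tau_1,\ldots,\tau_k$.
Let $M(\Gamma)\subset M\otimes\cO_{\PP^1}$ be the subsheaf defined by the conditions $v(t_i)\in M^{\tau_i}$.

Suppose that $k=n$, that all $t_i\neq0$, and that the $\tau_i$ generate $S_6$.
Over a small disc around $t_i$, take the $S_6$-cover induced from the $\langle\tau_i\rangle$-cover
$s^2=(t-t_i)^2-\epsilon$.
Glue these to the trivial cover of the complement, using the branch $s\approx t-t_i$.
For small $\epsilon\neq0$, we obtain the Galois closure of a connected simply branched cover of genus $g$,
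with a numbering of the fiber over $0$.
The bundles $\cV_M$ form a family over a disc containing $\epsilon=0$.
The member at $\epsilon=0$ is $M(\Gamma)$, since $s=\pm(t-t_i)$ there.
If we mark the pair interchanged by a transposition $\tau$, then $\cV'$ specializes in the same way to
$W(\Gamma\cup\{(0,\tau)\})$.

{\bf Step 2.}
Suppose that $M(\Gamma_1)\cong M\otimes\cO(-c)$ and that $M(\Gamma_2)$ is balanced.
Translate $\Gamma_2$ so that its points are non-zero, and multiply the points of $\Gamma_1$ by a small $\eta\neq0$.
We claim that the union gives a balanced bundle.

The inclusion $M(\Gamma_1)\subset M\otimes\cO$ is given by a polynomial matrix $P(t)$ of degree $c$,
whose leading coefficient may be taken to be the identity.
After rescaling, it is given by $P_\eta(t)=\eta^cP(t/\eta)$, which tends to the scalar $t^c$ as $\eta\to0$.
Up to the twist by $\cO(-c)$, the bundle of the union is thus defined by the conditions
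$v(t_i)\in P_\eta(t_i)^{-1}M^{\tau_i}$ at the points of $\Gamma_2$.
These subspaces tend to $M^{\tau_i}$, and the claim follows.

{\bf Step 3.}
For $M=\St$ or $M=W$ and for each $k\leq5$, we find a configuration of size $k$ with $M(\Gamma)$ balanced.
For $M=\St$, take $\tau_i=(i\ \,i+1)$. The $k$ linear conditions are independent, so that
$M(\Gamma)\cong\cO(-1)^k\oplus\cO^{5-k}$.

Let $M=W$, so that $\deg W(\Gamma)=-3k$. We describe the $\tau_i$ as matchings of $\Omega$.
The cases $k=0,1$ are clear.
For $k=2$, take two matchings whose union is a hexagon.
Then $H^0(W(\Gamma))=W^{\tau_1}\cap W^{\tau_2}=0$, so that $W(\Gamma)\cong\cO(-1)^4\oplus\cO(-2)$.

For $k=3$, take the matchings $12|45|36$, $23|56|14$, $13|46|25$.
An element of $W$ orthogonal to all the $W^{\tau_i}$ changes sign along every edge of their union.
This graph is connected and contains a triangle, so that $\sum_iW^{\tau_i}=W$.
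Hence the evaluation map $H^0(W\otimes\cO(1))\to\bigoplus_iW/W^{\tau_i}$ is surjective.
Thus $H^1(W(\Gamma)\otimes\cO(1))=0$ and $W(\Gamma)\cong\cO(-1)\oplus\cO(-2)^4$.

For $k=5$, write $\Omega={\bf Z}/5{\bf Z}\cup\{\infty\}$ and let $T$ be the translation by $1$.
Let $\tau$ be the matching $\infty0|12|34$ and set $\xi:=e^{2\pi i/5}$.
Take $t_j=\xi^j$ and $\tau_j=T^j\tau T^{-j}$.
The space $H^0(W(\Gamma)\otimes\cO(2))$ consists of the polynomials $v(t)$ of degree $\leq2$
with $v(\xi^j)\in T^jW^\tau$ for all $j$. It is stable under $v(t)\mapsto T^{-1}v(\xi t)$.
If it is non-zero, it contains an eigenvector $v$.
The three coefficients of $v$ then lie in three distinct eigenspaces of $T$.
Identify $W$ with the space of functions on ${\bf Z}/5{\bf Z}$ by restriction.
Then $v(1)$ is a non-zero element of $W^\tau$ with two vanishing Fourier coefficients.
On the other hand, the element of $W^\tau$ with value $b$ on $\{1,2\}$ and value $c$ on $\{3,4\}$
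has the Fourier coefficients
$$
b+c,
\qquad
-\frac32(b+c)+i\left(\sin\frac{2\pi l}{5}+\sin\frac{4\pi l}{5}\right)(b-c)
\quad(1\leq l\leq4).
$$
The four sums of sines are distinct and non-zero, so that any two of these linear forms are independent.
This is a contradiction. Hence $W(\Gamma)\cong\cO(-3)^5$.

For $k=4$, delete one point from the last configuration.
The resulting bundle lies between $\cO(-3)^5$ and $\cO(-2)^5$, and is therefore balanced.

{\bf Step 4.}
By Steps 2 and 3, there are configurations of every size with $\St(\Gamma)$ balanced, and likewise for $W$.
Such a configuration of size $k\geq6$ is obtained as $\Gamma_1\cup\Gamma_2$,
where $\Gamma_1$ is the configuration of size $5$ in Step 3.
Regard transpositions as edges of the complete graph on $\{1,\ldots,6\}$.
The edges of $\Gamma_1$ form a path or an orbit under a $5$-cycle.
In both cases, they form a connected graph on at least five vertices.
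Conjugating $\Gamma_2$ by an element of $S_6$, we may assume that $\Gamma_1$ and one edge of $\Gamma_2$
generate $S_6$.

Taking $k=n\geq6$ in Step 1, we get the assertions for $\cE$ and $\cV$.
For $\cV'$, take $k=n+1\geq7$, translate another point of $\Gamma_2$ to $0$,
and use its transposition to mark the pair.
Since $\cP_g$ is irreducible, the three conditions hold simultaneously at a general point.
\end{proof}

\section{Elliptic surfaces containing a general cover}\label{sect:4}

In this section, we fix a point of $\cP_g$ at which $\cE$, $\cV$, $\cV'$ are balanced.
Values at $t=0$ of functions on $\widetilde C$ are taken at the point given by our numbering of $\pi^{-1}(0)$.

\subsection{The generic fiber}
Set $\alpha:=\lceil3n/5\rceil$ and $\beta:=\lceil(3n-2)/5\rceil$.
Checking the five residues of $n$ modulo $5$, we get
\begin{equation}\label{eqn:m}
m:=\alpha+\beta-n=\lceil n/5\rceil.
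\end{equation}
The smallest summands of $\cV$, $\cV'$, $\cE$ have degrees $-\alpha$, $-\beta-1$, $\lfloor n/5\rfloor$. Hence
\begin{equation}\label{eqn:van}
H^1(\cV(\alpha-1))=0,\qquad H^1(\cV'(\beta))=0,\qquad H^1(\cE(-m))=0.
\end{equation}
Our parameter space is the vector space
$$
\Pi:=H^0(\cV'(\alpha))\times H^0(\cV(\beta)).
$$
By the first two equalities of \eqref{eqn:van}, evaluation at $0$ gives a surjective linear map
\begin{equation}\label{eqn:ev}
\Pi\to N\times(W/N)=N\times N'.
\end{equation}

We have $\cV_{\sgn}\cong\cO(-n)$. Let $\vartheta$ be a generator of $H^0(\cV_{\sgn}(n))$.
It is a section of $\widetilde\pi^*\cO(n)$ with simple zeros at the ramification points of $\widetilde\pi$
and no other zeros. For $(v_1,v_2)\in\Pi$, set
$$
a:=(v_1\wedge v_2)/\vartheta.
$$
By \eqref{eqn:m}, this is an $S_6$-equivariant rational section of $Z\otimes\widetilde\pi^*\cO(m)$
with values in the cone $Y$. We evaluate $A$, $B$, $x_{ij}$, $y_{ij}$ on it, using a local generator of $\cO(m)$.

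\begin{lemma}\label{Lemma4.1}
The functions $A$ and $B$ are regular on $\widetilde C$.
The function $x_{ij}$ is regular except at the fixed points of $(ij)$, where it has poles of order at most $2$.
\end{lemma}

\begin{proof}
The section $a$ is regular away from the ramification points.
Near a fixed point of $(12)$, write $v_l=v_l^++s\,v_l^-$ as in \eqref{eqn:local}. Then
$$
a=\frac{s}{\vartheta}\,\lambda(s)\left((v_1^++v_1^-)\wedge(v_2^++v_2^-)\right),
$$
and $s/\vartheta$ is a unit. We conclude by Lemma~\ref{Lemma2.2} and equivariance.
\end{proof}

Since $v_1(0)\in N$, we have $a(0)\in\C e+R$.
By \eqref{eqn:ev} and Lemma~\ref{Lemma2.3} (2), a general point of $\Pi$ gives
\begin{equation}\label{eqn:a0}
a(0)=\gamma e+r(\kappa,u)
\end{equation}
with $\gamma\in\C$ and with $(\kappa,u_3,\ldots,u_6)$ general.

\begin{lemma}\label{Lemma4.2}
For a general point of $\Pi$, the function $\Delta(a)$ does not vanish identically.
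\end{lemma}

\begin{proof}
We work at the generic point of $\Pi$, i.e., over the field $L:=\C(\Pi)$.
By \eqref{eqn:ev}, $L$ is purely transcendental over $\C(N\times N')$, and hence over $\C(R)$.
By Lemma~\ref{Lemma2.3} (2), $\kappa^2$ is not a square in $L$.

Assume $\Delta(a)=0$. Then \eqref{eqn:W} reads $y^2=(x-\rho)^2(x+2\rho)$, where
$\rho=-3B/(2A)\in L(t)$ and $\rho(0)=\kappa^2/3$.
If $x_{13}=\rho$ identically, then $x_{34}=\rho$ by Galois conjugation.
This is false at $t=0$ by Lemma~\ref{Lemma2.3} (1).
Hence $h:=y_{13}/(x_{13}-\rho)$ is a well-defined element of $L((t))$, and $h^2=x_{13}+2\rho$.
The right hand side is regular at $t=0$, with value $\kappa^2$. Thus $\kappa^2=h(0)^2$, a contradiction.
\end{proof}

Let $(v_1,v_2)$ be general, and choose a rational generator of $\cO(m)$.
By Proposition~\ref{Proposition2.1} (2) and Lemma~\ref{Lemma4.2}, $a$ defines a six-pointed genus one curve
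with a differential over $\C(\widetilde C)$.
By equivariance, each Galois conjugate of this object is isomorphic to the object obtained by renumbering the points.
The isomorphisms are unique, so they form a descent datum. It is effective because $\sum p_i$ is ample.
We obtain a smooth genus one curve $X$ over $\C(t)$, a differential $\omega$ on $X$,
and a closed point of degree $6$ with residue field $\C(C)$.

If the generator of $\cO(m)$ is multiplied by a function, then $\omega$ is multiplied by the same function.
We thus identify $\cO(m)$ with a line bundle of differentials on $X$.

\subsection{The surface}

\begin{proposition}\label{Proposition4.3}
For a general point of $\Pi$, there is a smooth projective surface $f\colon S\to\PP^1$ with generic fiber $X$
and with the following properties.
\begin{itemize}
\item[(1)]
The closure of the point of degree $6$ is smooth, and is thus identified with $C$.
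\item[(2)]
We have $\omega_{S/\PP^1}\subset f^*\cO(m)$ as sheaves of rational relative differentials.
\item[(3)]
The fiber $F=f^{-1}(0)$ is a reduced cycle of at least two smooth rational $(-2)$-curves.
One component $\Theta$ contains $p_3,\ldots,p_6$ and does not contain $p_1,p_2$.
It has a coordinate $u$ such that $u(p_i)=u_i$ for $i\geq3$, with $u_i$ as in \eqref{eqn:a0},
and such that $\Theta$ meets the rest of $F$ at $u=0,\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
Start with the relatively minimal model of $X$, and blow up the singular points of the closure $\overline C$
of the point of degree $6$ until $\overline C$ is smooth. This defines $S$, and (1) holds.

Fix $t_0\in\PP^1$ and let $\omega$ be a generator of $\cO(m)$ at $t_0$.
Since $\pi$ has an unramified point over $t_0$, the minimal model is locally isomorphic to that of the Jacobian.
By Lemma~\ref{Lemma4.1}, the equation \eqref{eqn:W} associated with $\omega$ is integral at $t_0$.
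Hence $\omega$, as a rational section of the relative canonical bundle, has order $\leq0$
along every component of the fiber of the minimal model.
We prove that this property survives each blow-up.

Let $P$ be a singular point of $\overline C$ over $t_0$.
The branches of $\overline C$ over $t_0$ are local sections, except for at most one of ramification index $2$.
Thus either two branches meet at $P$, one of which is a section,
or $P$ is a unibranch double point whose intersection number with the fiber is $2$.
In both cases the fiber is smooth at $P$. Choose local coordinates $(t-t_0,w)$ centered at $P$.

Suppose that $\omega$ has order $0$ along the component through $P$.
Then $\omega$ is a holomorphic multiple of $dw$ near $P$.
If the sheets $p_i$ and $p_j$ both tend to $P$, then
$z_{ij}:=\int_{p_j}^{p_i}\omega=O(w(p_i)-w(p_j))$ tends to $0$.
Since $A$ and $B$ are bounded, we get $x_{ij}=\wp(z_{ij})\sim z_{ij}^{-2}$.
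If $p_i$ and $p_j$ belong to different branches, this contradicts Lemma~\ref{Lemma4.1}.
If $P$ is unibranch, then $t-t_0=s^2$ and $w=O(s^2)$ along the branch.
Hence $z_{ij}=O(w(s)-w(-s))=O(s^3)$, which again contradicts Lemma~\ref{Lemma4.1}.

The order of $\omega$ along the component through $P$ is therefore $\leq-1$.
Its order along the exceptional curve is larger by one, and hence is $\leq0$. This proves (2).

Finally, let $t_0=0$. By \eqref{eqn:a0} and Lemma~\ref{Lemma2.3} (1), the equation \eqref{eqn:W} has nodal reduction.
It is thus minimal, the fiber of the minimal model is of type $I_l$, and $\omega$ has order $0$ along it.
By the above argument, no point over $0$ is blown up.
Two sections meet the same component if and only if their difference reduces to a smooth point of
\eqref{eqn:W} \cite[Chap.\,IV, Sect.\,9]{Silverman}.
Hence (3) follows from Lemma~\ref{Lemma2.3} (1).
\end{proof}

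\subsection{The linear system $|C+\Theta|$}

\begin{proposition}\label{Proposition4.4}
The restriction map
$$
H^0(S,\cO_S(C+\Theta))\to H^0(\Theta,\cO_\Theta(C+\Theta))
$$
is surjective.
\end{proposition}

\begin{proof}
Set $\cG:=f_*\cO_S(C)$. We have an exact sequence
$$
0\to\cO_{\PP^1}\to\cG\to\pi_*\cO_C(C)\to R^1f_*\cO_S,
$$
whose last term is locally free \cite[Chap.\,III, Sect.\,11]{BHPV}.
By adjunction and Proposition~\ref{Proposition4.3} (2),
$$
\cO_C(C)=\omega_{C/\PP^1}\otimes\omega_{S/\PP^1}^{-1}|_C\ \supset\ \omega_{C/\PP^1}\otimes\pi^*\cO(-m).
$$
By duality, $\cE$ is the kernel of the trace map $\pi_*\omega_{C/\PP^1}\to\cO_{\PP^1}$.
On the generic fiber, the coboundary map in the above sequence is the sum of the residues against $\omega$,
i.e., the trace. It therefore vanishes on $\cE(-m)$, and we get an inclusion
$$
\cE(-m)\subset\cG/\cO_{\PP^1}
$$
of sheaves of rank $5$. By the third equality of \eqref{eqn:van}, it follows that $H^1(\PP^1,\cG)=0$.

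Since $F$ is reduced and connected with trivial dualizing sheaf, we have $H^1(F,\cO_F(C))=0$.
Hence $R^1f_*\cO_S(C)$ vanishes near $0$, and the sequence
$$
0\to\cG\to f_*\cO_S(C+\Theta)\to f_*\cO_\Theta(C+\Theta)\to0
$$
is exact. Taking global sections, we get the result.
\end{proof}

\section{The unirationality of $\cH_{g,6}$}\label{sect:5}

\begin{proof}[Proof of Theorem~\ref{Theorem0.2}]
{\bf Step 1.}
We apply the construction of Sect.\,\ref{sect:4} to the universal cover over $k:=\Q(\cP_g)$.
This is possible by Proposition~\ref{Proposition3.1}.
The Galois closure, the bundles $\cV$ and $\cV'$, the section $\vartheta$ and the vector space $\Pi$
are defined over $k$. Hence the curve $X$ is defined over $k(\Pi)(t)$.
The minimal model and the successive blow-ups of the singular locus of $\overline C$ are canonical,
so that $S$ is defined over $k(\Pi)$.
The same holds for $\Theta$, which is characterized by containing the four unmarked points.

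Spreading out, we obtain an irreducible variety $\Xi$ over $\Q$ that parametrizes a general point of $\cP_g$,
a general point of $\Pi$, and a member of $|C+\Theta|$.
It is birational over $\Q$ to $\cP_g\times\PP^\nu$ for some $\nu$.

{\bf Step 2.}
Regard $\sigma\in H^0(S,\cO_S(C+\Theta))$ as a rational function on $S$, and set $\varphi:=(t\sigma)|_\Theta$.
By Propositions~\ref{Proposition4.3} (3) and \ref{Proposition4.4}, $\varphi$ can be any rational function of $u$
that has at most simple poles at $u_3,\ldots,u_6$, has no other poles, and vanishes at $u=0,\infty$.

Every rational function of degree $4$ with simple zeros and poles takes this form
after two of its zeros are moved to $0$ and $\infty$.
By the Riemann existence theorem, any six distinct points of $\C^*$ are the critical values of such a function.
Recall from \eqref{eqn:a0} that the $u_i$ are general, even when the point of $\cP_g$ is fixed.
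Hence, for a fixed general point of $\cP_g$, the critical values $(c_1,\ldots,c_6)$ of a general $\varphi$
fill a dense subset of $\C^6$.

Take $\varphi$ general, and let $C_\epsilon\in|C+\Theta|$ be the divisor of the section $1+\epsilon\sigma$.
The curve $C_0=C+\Theta$ is connected, and its only singularities are the nodes $p_3,\ldots,p_6$.
Since $\varphi$ has poles at these points, the section $\sigma$ does not vanish there.
Hence $C_\epsilon$ is smooth and connected for small $\epsilon\neq0$.
Its genus is $g+4-1=g+3$, and $C_\epsilon\cdot F=6$.
Thus $f|_{C_\epsilon}$ is a cover of degree $6$ whose branch divisor has degree $2n+6$.

{\bf Step 3.}
We prove that the rational map $\Xi\dashrightarrow{\rm Sym}^{2n+6}\PP^1$ given by the branch divisor is dominant.
We may assume that the branch points $t_1,\ldots,t_{2n}$ of $C$ are finite.
Each of them deforms to a branch point $t_i(\epsilon)$ of $C_\epsilon$.
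Near a critical point of $\varphi$, the curve $C_\epsilon$ has the equation $t+\epsilon\cdot t\sigma=0$, i.e.,
$$
t=-\epsilon\,\varphi(u)+O(\epsilon^2).
$$
This gives the remaining six branch points
$$
t'_l(\epsilon)=-\epsilon c_l+O(\epsilon^2)\qquad(1\leq l\leq6).
$$

Let $\Sigma\subset\C^{2n}\times\C^6$ be the inverse image of the closure of the image of $\Xi$.
Blow up $\C^{2n}\times\{0\}$, and let $\widetilde\Sigma$ be the strict transform of $\Sigma$.
The arc $((t_i(\epsilon)),(t'_l(\epsilon)))$ lies in $\Sigma$. Its limit on the exceptional divisor is
$$
\left((t_1,\ldots,t_{2n}),\,(c_1:\cdots:c_6)\right)\in\C^{2n}\times\PP^5.
$$
The $t_i$ are general, because $C$ is. By Step 2, these limits are therefore Zariski dense in the exceptional divisor.
Hence $\widetilde\Sigma$ contains the exceptional divisor.
Since no component of a strict transform lies in that divisor, $\widetilde\Sigma$ is the whole blow-up.
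This proves the dominance.

{\bf Step 4.}
By Step 3, the curve $C'$ corresponding to a general point of $\Xi$ is simply branched and is unramified over $0$.
Since
$$
C'\cdot\Theta=C\cdot\Theta+\Theta^2=4-2=2,
$$
the set $C'\cap\Theta$ is a pair of distinct points of the fiber of $C'$ over $0$.
We obtain a rational map $\Xi\dashrightarrow\cP_{g+3}$ defined over $\Q$.
By Step 3, its image has dimension $2n+6=\dim\cP_{g+3}$.
Since $\cP_{g+3}$ is irreducible, the map is dominant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Theorem0.1}]
The space $\cH_{0,6}$ is dominated by the space of rational functions of degree $6$.
For $g\geq1$, the map $\cP_g\to\cH_{g,6}$ is dominant.
By Theorem~\ref{Theorem0.2}, it suffices to prove that $\cP_g$ is unirational over $\Q$ for $g=1,2,3$.

In these cases, ${\mathcal M}_{g,6}$ is unirational over $\Q$.
Indeed, choose six general points of $\PP^2$ and a curve through them in the linear system of cubics,
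of quartics singular at a fixed point, or of all quartics, respectively.
Since $6>2g-2$, the spaces $H^0(C,\cO_C(p_1+\cdots+p_6))$ form a vector bundle over the stack ${\mathcal M}_{g,6}$.
Its total space is irreducible and is dominated by a rational variety over $\Q$.
The functions $h$ of degree $6$ that are simply branched form a non-empty open subset,
and $(C,p_1,\ldots,p_6,h)\mapsto(C,1/h,\{p_1,p_2\})$ maps this subset onto $\cP_g$.
This completes the proof.
\end{proof}

The general fibers of the map in Theorem~\ref{Theorem0.2} play no role in the proof, and we have not determined them.

\begin{question}
Is $\cH_{g,6}$ stably rational, or even rational, for every $g$?
\end{question}

\section{Appendix}\label{sect:6}

We verify the facts about representations used in Sect.\,\ref{subsect:1.2}.
The outer automorphism interchanges the cycle types $2$ and $2^3$, $3$ and $3^2$, $3\cdot2$ and $6$,
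and it fixes the others. This gives the character of $W$.
The character of $S^{(3,3)}$ is the number of stable triples minus the number of stable pairs.
The characters of exterior and symmetric squares are given by $(\chi(h)^2\mp\chi(h^2))/2$.

\begin{center}
\small
\begin{tabular}{|c|rrrrrrrrrrr|}\hline
cycle type&$1$&$2$&$2^2$&$2^3$&$3$&$3\cdot2$&$3^2$&$4$&$4\cdot2$&$5$&$6$\\
class size&$1$&$15$&$45$&$15$&$40$&$120$&$40$&$90$&$90$&$144$&$120$\\ \hline
$\St$&$5$&$3$&$1$&$-1$&$2$&$0$&$-1$&$1$&$-1$&$0$&$-1$\\
$W$&$5$&$-1$&$1$&$3$&$-1$&$-1$&$2$&$1$&$-1$&$0$&$0$\\
$S^{(3,3)}$&$5$&$1$&$1$&$-3$&$-1$&$1$&$2$&$-1$&$-1$&$0$&$0$\\
$\Lambda^2W$&$10$&$-2$&$-2$&$2$&$1$&$1$&$1$&$0$&$0$&$0$&$-1$\\
$Z$&$10$&$2$&$-2$&$-2$&$1$&$-1$&$1$&$0$&$0$&$0$&$1$\\
${\rm Sym}^2Z$&$55$&$7$&$7$&$7$&$1$&$1$&$1$&$-1$&$-1$&$0$&$1$\\ \hline
\end{tabular}
\end{center}

\medskip
All representations of $S_6$ are self-dual and defined over $\Q$.
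The table shows that $Z\cong\Lambda^2W\otimes\sgn$ and that $W\otimes\sgn\cong S^{(3,3)}$.
A transposition has the eigenvalue $-1$ on $W$ with multiplicity $3$.
Hence $\det W=\sgn$ and $\Lambda^4W^\vee\cong W\otimes\sgn\cong S^{(3,3)}$.
Finally, the multiplicity of $S^{(3,3)}$ in ${\rm Sym}^2Z$ is
$$
\frac{275+105+315-315-40+120+80+90+90}{720}=1.
$$

\end{document}
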